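\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[1]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Ag}{\operatorname{Ag}}

\title{Borell's Noise Stability Bound on the Discrete Cube\\ and the Exact Order of Agreement for Correlated Sources}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Borell's theorem says that half-spaces maximize Gaussian noise stability. We prove that its bound holds for all subsets of $\{-1,1\}^n$, with no assumption on influences, up to a factor depending only on the correlation. This improves the small-set expansion theorem by the optimal power of a logarithm. We obtain it from a logarithmic improvement of hypercontractivity for sets, valid for every finite source with full support. As an application, two parties who observe such a source and do not communicate can agree on a uniform element of an $M$-point set with optimal probability of order
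\[
    M^{-\theta}(\log M)^{-(1-\theta)/2},
\]
where $\theta$ is determined by the hypercontractivity region of the source. For correlated bits with a fixed noise rate, this closes the gap between the upper and lower bounds of Bogdanov and Mossel. The proof adapts the perturbation method behind Talagrand's convolution bound, which Marsh extended to finite state spaces, to real powers of a smoothed function.
\end{abstract}

\section{Introduction}

Let $X$ be uniform on $\{-1,1\}^n$, and obtain $Y$ by flipping each coordinate of $X$ independently with probability $(1-\rho)/2$, where $0<\rho<1$. Hypercontractivity \cite{Bonami,Beckner} gives the small-set expansion bound (see \cite{KKL,ODonnell})
\begin{equation}\label{eq:sse}
    \P(X\in A,\ Y\in A)\leq\alpha^{2/(1+\rho)},\qquad \alpha:=\P(X\in A).
\end{equation}
More is known in Gauss space. For standard Gaussians $G,G'$ with correlation $\rho$, put
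\[
    \Gamma_\rho(\alpha,\beta):=\P(G\geq a,\ G'\geq b),\qquad\text{where }\P(G\geq a)=\alpha,\quad \P(G'\geq b)=\beta.
\]
Borell \cite{Borell} proved that $\Gamma_\rho(\alpha,\beta)$ is the largest joint probability of two sets of Gaussian measures $\alpha$ and $\beta$, in any dimension. As $\alpha\to0$, the quantity $\Gamma_\rho(\alpha,\alpha)$ has order $\alpha^{2/(1+\rho)}(\log\frac1\alpha)^{-\rho/(1+\rho)}$ (see \cite{KKMO}), and Hamming balls approach it as $n\to\infty$. So \eqref{eq:sse} exceeds the Gaussian value by an unbounded factor, and the question is whether some family of sets in the cube realizes that factor.

Borell's inequality itself fails on the cube, as the set $\{x_1=1\}$ shows. The Majority Is Stablest theorem \cite{MOO} recovers it for sets of small influences, with an additive error. The refinements of hypercontractivity in \cite{KS,YAC} determine exponential rates for sets whose measure is exponentially small in $n$. To our knowledge, no dimension-free bound for arbitrary sets has improved the order of \eqref{eq:sse}. Our first theorem shows that the Gaussian value always gives the correct order.

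\begin{theorem}\label{thm:cube}
    For all $0<\rho<1$, $n\geq1$ and $A,B\subseteq\{-1,1\}^n$ of measures $\alpha,\beta$,
    \[
        \P(X\in A,\ Y\in B)\leq C_\rho\,\Gamma_\rho(\alpha,\beta),\qquad C_\rho:=5000\left(\frac{1+\rho}{1-\rho}\right)^{10}.
    \]
\end{theorem}

The underlying inequality does not need bits. By a \emph{source} we mean a law $P$ on a finite product $\cX\times\cY$ with $P(x,y)>0$ for all $x,y$. Let $(X_i,Y_i)$ be independent with law $P$, and write $X=(X_1,\dots,X_n)$ and $Y=(Y_1,\dots,Y_n)$. Set
\[
    k(x,y):=\frac{P(x,y)}{P_X(x)P_Y(y)},\qquad \kappa:=\frac{\max k}{\min k},\qquad \Lambda(x):=\log\frac ex.
\]
The \emph{hypercontractivity region} $\cR$ is the compact set of $(s,t)\in[0,1]^2$ such that
\[
    \E\big[f(X_1)^sg(Y_1)^t\big]\leq(\E f(X_1))^s(\E g(Y_1))^t\qquad\text{for all positive }f,g.
\]
We use two classical facts about it \cite{AG,Bonami,ODonnell}. First, it tensorizes: if $(s,t)\in\cR\cap(0,1)^2$, then $\E[F(X)H(Y)]\leq\|F\|_{1/s}\|H\|_{1/t}$ for every $n$ and all $F,H\geq0$. Second, for $\rho$-correlated uniform bits, $(s,t)\in\cR$ exactly when $(1-s)(1-t)\geq\rho^2st$.

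\begin{theorem}\label{thm:sets}
    Let $P$ be a source and $(s,t)\in\cR\cap(0,1)^2$. For every $n$, and all $u:\cX^n\to[0,1]$ and $v:\cY^n\to[0,1]$ with means $\alpha,\beta>0$,
    \[
        \E[u(X)v(Y)]\leq\frac{16\kappa^{10}}{st}\cdot\frac{\alpha^s}{\Lambda(\alpha)^{(1-s)/2}}\cdot\frac{\beta^t}{\Lambda(\beta)^{(1-t)/2}}.
    \]
\end{theorem}

Our application is to the extraction of common randomness. One party sees $X$ and the other sees $Y$. Each may use private randomness, and each must output a uniformly distributed element of $\mathbb{Z}/M\mathbb{Z}$. Let $\Ag_P(M)$ be the supremum, over $n$ and over all such protocols, of the probability that the outputs coincide. For uniform bits that differ with probability $\varepsilon<\frac12$, Bogdanov and Mossel \cite{BM} proved that the optimal probability of agreeing on $m$ bits is at most $2^{-m\varepsilon/(1-\varepsilon)}$. For large $m$ they gave a protocol achieving a constant times $(m\varepsilon)^{-1/2}2^{-m\varepsilon/(1-\varepsilon)}$. Large alphabets were studied in \cite{CMN} and limited communication in \cite{GR}, but as far as we know the polynomial gap has remained. We determine the order for every source.

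\begin{theorem}\label{thm:agree}
    Let $P$ be a source and $\theta:=\max\{s+t-1:(s,t)\in\cR\}$. There are constants $0<c\leq C<\infty$, depending only on $P$, such that for all $M\geq2$,
    \[
        \frac{c}{M^{\theta}(\log M)^{(1-\theta)/2}}\leq\Ag_P(M)\leq\frac{C}{M^{\theta}(\log M)^{(1-\theta)/2}}.
    \]
    In particular, for uniform bits that differ with a fixed probability $\varepsilon\in(0,\frac12)$, the optimal probability of agreeing on $m$ bits has order
    \[
        m^{-\frac{1-2\varepsilon}{2-2\varepsilon}}\,2^{-\frac{m\varepsilon}{1-\varepsilon}},
    \]
    with or without private randomness.
\end{theorem}

Thus neither bound in \cite{BM} has the exact order. Our constants depend on the source. We do not know whether $C_\rho$ in Theorem~\ref{thm:cube} can be replaced by an absolute constant.

The method comes from Talagrand's convolution conjecture \cite{Talagrand}, which asks for a gain of $\sqrt{\log\eta}$ over Markov's inequality for a smoothed density. The Gaussian case is due to Eldan and Lee \cite{EL} and Lehec \cite{Lehec}. Lu, Guo and Fang \cite{LGF} proved the conjecture by perturbing the reverse heat process, following Chen \cite{Chen} and Xiang and Zhang \cite{XZ}. Our starting point is Marsh's extension to finite state spaces \cite{Marsh}. There one conditions on the unsmoothed point, which makes the coordinates independent, and works with their full conditional laws. A variance inequality then shows that the cost of the perturbation does not depend on the dimension. We carry out this plan in the infinitesimal form found by Shaposhnikov \cite{Shap} for the cube. The stopped coordinate martingale, the comparison across a level set and the energy estimate below are versions of his arguments for general alphabets.

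Two steps are new. The first is a proof of Talagrand's bound for $g^r$, where $g$ is a smoothed function and $r\geq1$ is real. For integer $r$ this can be deduced from \cite{Marsh}, but we need all $r$. Under the weight $g^r$, conditioning no longer makes the coordinates independent, and cross terms appear in the variance of the perturbation. We control them by a covariance under the conditional law of the unsmoothed point, and this covariance has a favorable sign. The second step is to apply the resulting bound on both sides of a hypercontractive inequality, gaining one logarithm for each set.

\section{Main proof}

Let $\pi$ be a probability measure with full support on a finite set $E$, let $\mu:=\pi^{\otimes n}$, and let $\kappa\geq1$. We call $g:E^n\to(0,\infty)$ a \emph{$\kappa$-mixture} if it is a finite sum
\begin{equation}\label{eq:mixture}
    g(y)=\sum_{z}m(z)\prod_{i=1}^nh_{z,i}(y_i),
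\end{equation}
where $m(z)>0$ and $0<h_{z,i}(a)\leq\kappa h_{z,i}(b)$ for all $z,i$ and $a,b\in E$. The following lemma, proved in Section~\ref{sec:tail}, is the source of the logarithmic gain.

\begin{lemma}[Tail bound for powers]\label{lem:tail}
    Let $g$ be a $\kappa$-mixture and $r\geq1$. For every $\eta>1$,
    \[
        \mu\left(g^r>\eta\int g^r\,d\mu\right)\leq\frac{(2\kappa^5)^r}{\eta\sqrt{\log\eta}}.
    \]
\end{lemma}

We use it through an improvement of H\"older's inequality.

\begin{lemma}\label{lem:holder}
    Let $g$ be a $\kappa$-mixture, let $0<t<1$, and let $v:E^n\to[0,1]$ have mean $\beta>0$. Then
    \[
        \int gv\,d\mu\leq\frac{4\kappa^5}{t}\cdot\frac{\beta^t}{\Lambda(\beta)^{(1-t)/2}}\,\|g\|_{1/(1-t)}.
    \]
\end{lemma}
\begin{proof}
    Put $r:=1/(1-t)$ and $D:=(2\kappa^5)^r\geq2$, and normalize $\|g\|_r=1$. For $0<x\leq1$, let $\eta:=2D/(x\sqrt{\Lambda(x)})$. Since $1/x=e^{\Lambda(x)-1}$ and $\Lambda(x)\leq e^{\Lambda(x)-1}$, we have $\eta\geq4e^{(\Lambda(x)-1)/2}\geq e^{\Lambda(x)/2}$. Lemma~\ref{lem:tail} therefore gives $\mu(g^r>\eta)\leq x/\sqrt2$. Hence the decreasing rearrangement $g^*$ of $g$ satisfies
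    \[
        g^*(x)\leq\eta^{1/r}\leq4\kappa^5x^{t-1}\Lambda(x)^{-(1-t)/2}.
    \]
    Now $\int gv\,d\mu\leq\int_0^\beta g^*(x)\,dx$, and $\Lambda(x)\geq\Lambda(\beta)$ for $x\leq\beta$. Integrating proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sets}]
    The function
    \[
        Tu(y):=\E[u(X)\mid Y=y]=\sum_xP_X^{\otimes n}(x)u(x)\prod_{i=1}^nk(x_i,y_i)
    \]
    is a $\kappa$-mixture on $\cY^n$. By Lemma~\ref{lem:holder},
    \[
        \E[u(X)v(Y)]\leq\frac{4\kappa^5}{t}\cdot\frac{\beta^t}{\Lambda(\beta)^{(1-t)/2}}\,\|Tu\|_{1/(1-t)}.
    \]
    Choose $H\geq0$ with $\|H\|_{1/t}=1$ and $\E[u(X)H(Y)]=\|Tu\|_{1/(1-t)}$. The function $T^*H(x):=\E[H(Y)\mid X=x]$ is a $\kappa$-mixture on $\cX^n$, so a second application of the lemma gives
    \[
        \|Tu\|_{1/(1-t)}=\E[u(X)\,T^*H(X)]\leq\frac{4\kappa^5}{s}\cdot\frac{\alpha^s}{\Lambda(\alpha)^{(1-s)/2}}\,\|T^*H\|_{1/(1-s)}.
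    \]
    Finally, $\|T^*H\|_{1/(1-s)}\leq\|H\|_{1/t}=1$ by tensorized hypercontractivity and duality.
\end{proof}

\begin{remark}
    Some positivity assumption is necessary. If $X=Y$, then $(\frac12,\frac12)\in\cR$, while $u=v=\one_A$ gives $\E[u(X)v(Y)]=\alpha$ with no logarithmic gain.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
    Here $\kappa=(1+\rho)/(1-\rho)$. We may assume $0<\alpha\leq\beta$ and $\alpha<1$, so the Gaussian thresholds satisfy $a\geq b$. Put $\gamma:=\sqrt{1-\rho^2}$.

    Suppose first that $b\leq\rho a+\gamma$. For $x\geq a$ we have $\P(G'\geq b\mid G=x)\geq\P(G\geq1)>\frac17$. Thus $\Gamma_\rho(\alpha,\beta)\geq\alpha/7$, and the trivial bound $\P(X\in A,Y\in B)\leq\alpha$ suffices.

    Now suppose $b>\rho a+\gamma$. Then $a,b>0$ and $a-\rho b\geq b-\rho a>\gamma$. Define
    \[
        s:=\frac{a-\rho b}{\gamma^2a},\qquad t:=\frac{b-\rho a}{\gamma^2b},\qquad q(x,y):=\frac{x^2-2\rho xy+y^2}{2\gamma^2}.
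    \]
    One checks that $1-s=\rho tb/a$ and $1-t=\rho sa/b$. Hence $s,t\in(0,1)$ and $(1-s)(1-t)=\rho^2st$, so $(s,t)\in\cR$. Also $q(a,b)=(sa^2+tb^2)/2$. The Gaussian tail bounds $\alpha\leq e^{-a^2/2}/a$ and $\Lambda(\alpha)\geq a^2/2$ give
    \[
        \alpha^s\Lambda(\alpha)^{-(1-s)/2}\leq\sqrt2\,e^{-sa^2/2}/a,
    \]
    and similarly for $\beta$. By Theorem~\ref{thm:sets},
    \begin{equation}\label{eq:upper}
        \P(X\in A,\ Y\in B)\leq\frac{32\kappa^{10}e^{-q(a,b)}}{(sa)(tb)}.
    \end{equation}
    To bound $\Gamma_\rho$ from below, expand
    \[
        q(a+x,b+y)=q(a,b)+sa\,x+tb\,y+q(x,y).
    \]
    On the rectangle $0\leq x\leq1/(sa)$, $0\leq y\leq1/(tb)$ we have $x,y\leq\gamma$, so each of the last three terms is at most $1$. The density of $(G,G')$ is $e^{-q}/(2\pi\gamma)$, and therefore
    \[
        \Gamma_\rho(\alpha,\beta)\geq\frac{e^{-q(a,b)-3}}{2\pi(sa)(tb)}.
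    \]
    Comparing with \eqref{eq:upper} finishes the proof, since $64\pi e^3<5000$.
\end{proof}

For Theorem~\ref{thm:agree} we also need sets that attain the bound of Theorem~\ref{thm:sets}. They are constructed in Section~\ref{sec:extremal}.

\begin{lemma}[Extremal sets]\label{lem:extremal}
    Let $P$ be a source that is not a product measure. There is $c>0$ such that, for all sufficiently small $\alpha>0$, some $n$ and some $A\subseteq\cX^n$, $B\subseteq\cY^n$ satisfy
    \[
        \P(X\in A)\leq\alpha,\qquad\P(Y\in B)\leq\alpha,\qquad\P(X\in A,\ Y\in B)\geq c\,\alpha^{1+\theta}\Big(\log\frac1\alpha\Big)^{-(1-\theta)/2}.
    \]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:agree}]
    If $P$ is a product measure, then $\theta=1$ and $\Ag_P(M)=1/M$. Otherwise, Lemma~\ref{lem:interior} provides $(s,t)\in\cR\cap(0,1)^2$ with $s+t=1+\theta$. Given a protocol, let $u_j(x)$ and $v_j(y)$ be the conditional probabilities that the two parties output $j$. These functions have mean $1/M$, so by Theorem~\ref{thm:sets} the agreement probability is
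    \[
        \sum_j\E[u_j(X)v_j(Y)]\leq\frac{16\kappa^{10}}{st}\,M^{-\theta}(\log eM)^{-(1-\theta)/2}.
    \]

    For the lower bound we may assume that $M$ is large, since $\Ag_P(M)\geq1/M$. Take $A,B$ from Lemma~\ref{lem:extremal} with $\alpha=1/(4M)$, and use $M$ independent samples $(X^{(j)},Y^{(j)})$, $j\in\mathbb{Z}/M\mathbb{Z}$, each of length $n$. The first party draws a uniform index $J$ and outputs the first $j$ in the order $J,J+1,\dots$ with $X^{(j)}\in A$, or outputs $J$ if there is none. The second party does the same with $B$. Both outputs are uniform by cyclic symmetry. They agree whenever one sample lies in $A\times B$ and every other sample has $X^{(j)}\notin A$ and $Y^{(j)}\notin B$. Hence
    \[
        \Ag_P(M)\geq M\,\P(X\in A,\ Y\in B)\Big(1-\frac1{2M}\Big)^{M-1}\geq\frac M2\,\P(X\in A,\ Y\in B),
    \]
    which is the required bound.

    For correlated bits we have $\rho=1-2\varepsilon$. The maximum of $s+t$ subject to $(1-s)(1-t)\geq\rho^2st$ is attained at $s=t=1/(1+\rho)$, so $\theta=\varepsilon/(1-\varepsilon)$. When $M=2^m$, each party can read its index $J$ from $m$ further bits of the source, so private randomness is not needed.
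\end{proof}

\section{Tail bound for powers of mixtures}\label{sec:tail}

Fix a $\kappa$-mixture $g$, an exponent $r\geq1$ and a level $\eta>1$. Set
\[
    w:=\frac{g^r}{\int g^r\,d\mu},\qquad\nu:=w\mu,\qquad K:=\kappa^r.
\]
We write $y^{i\to b}$ for $y$ with its $i$th coordinate replaced by $b$. By \eqref{eq:mixture}, $w(y^{i\to b})\leq Kw(y)$.

We reveal the coordinates one at a time. Let $w_i:=\E_\mu[w\mid y_1,\dots,y_i]$, so that $w_0=1$ and $w_n=w$. Under $\nu$, the conditional law of $y_i$ given $y_1,\dots,y_{i-1}$ is $\lambda_i\pi$, where
\[
    \lambda_i(b):=\frac{w_i(y_1,\dots,y_{i-1},b)}{w_{i-1}(y_1,\dots,y_{i-1})}.
\]
Since $\lambda_i(a)\leq K\lambda_i(b)$ and $\lambda_i$ has $\pi$-mean one, $0<\lambda_i\leq K$. Let $\sigma$ be the first $i$ with $w_i>\eta$, or $n$ if there is none, and define
\[
    u_i(b):=\one_{\{i\leq\sigma\}}(\lambda_i(b)-1).
\]
The function $u_i$ on $E$ has $\pi$-mean zero, and it depends on $y$ only through $y_1,\dots,y_{i-1}$.

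The perturbation moves each coordinate towards smaller values of $u_i$. Its generator is $\cL:=\sum_i\cL_i$, where
\[
    \cL_i\varphi(y):=\sum_{b\in E}\pi(b)\big(u_i(y_i)-u_i(b)\big)_+\big(\varphi(y^{i\to b})-\varphi(y)\big).
\]
Put $q_i(y,b):=\pi(b)(u_i(b)-u_i(y_i))_+\geq0$. Exchanging the names of the old and new values of coordinate $i$ gives
\begin{equation}\label{eq:swap}
    \int\cL_i\varphi\,d\nu=\int\sum_{b}q_i(y,b)\,w(y^{i\to b})\big(\varphi(y)-\varphi(y^{i\to b})\big)\,d\mu(y).
\end{equation}
Making the same exchange only in the term containing $\varphi(y^{i\to b})$ gives
\begin{equation}\label{eq:score}
    \int\cL_i\varphi\,d\nu=\int\varphi S_i\,d\nu,\qquad
    S_i(y):=\sum_bq_i(y,b)\frac{w(y^{i\to b})}{w(y)}-\sum_b\pi(b)\big(u_i(y_i)-u_i(b)\big)_+.
\end{equation}
We call $S:=\sum_iS_i$ the \emph{score} of the perturbation. Taking $\varphi=1$ shows that $\int S\,d\nu=0$. If $w$ is replaced by the constant $1$ in this computation, the two sums in $S_i$ combine to $-u_i(y_i)$. Thus
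\begin{equation}\label{eq:muscore}
    \int\cL_i\varphi\,d\mu=-\int u_i(y_i)\varphi(y)\,d\mu(y).
\end{equation}
Finally, let $\delta_i(y):=\sum_b\pi(b)|u_i(b)-u_i(y_i)|$. The proof of Lemma~\ref{lem:tail} rests on three estimates. We prove the first one here, and the other two in Sections~\ref{sec:variance} and~\ref{sec:energy}.

\begin{lemma}[Level set comparison]\label{lem:comparison}
    We have $\eta\log\eta\cdot\mu(w>\eta)\leq\frac12\|S\|_{L^2(\nu)}$.
\end{lemma}

\begin{lemma}[Variance of the score]\label{lem:variance}
    We have $\int S^2\,d\nu\leq K^2(1+r\kappa^4)\sum_i\int\delta_i^2\,d\nu$.
\end{lemma}

\begin{lemma}[Stopped energy]\label{lem:energy}
    We have $\sum_i\int\delta_i^2\,d\nu\leq4K^2\log(K\eta)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:comparison}]
    Let $A:=\{w>\eta\}$. On $A$ we have $w_\sigma>\eta$, so
    \[
        \sum_iu_i(y_i)=\sum_{i\leq\sigma}(\lambda_i(y_i)-1)\geq\sum_{i\leq\sigma}\log\lambda_i(y_i)=\log w_\sigma>\log\eta.
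    \]
    The rates of $\cL$ are nonnegative, so $\cL\one_A\leq0$ on $A$ and $\cL\one_A\geq0$ off $A$. Hence $(w-\eta)\cL\one_A\leq0$ everywhere. By \eqref{eq:score} and \eqref{eq:muscore},
    \[
        -\int_AS\,d\nu=-\int w\,\cL\one_A\,d\mu\geq-\eta\int\cL\one_A\,d\mu=\eta\int_A\sum_iu_i(y_i)\,d\mu\geq\eta\log\eta\cdot\mu(A).
    \]
    Since $S$ has $\nu$-mean zero, the left side equals $\int(\frac12-\one_A)S\,d\nu\leq\frac12\|S\|_{L^2(\nu)}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tail}]
    For $\eta<e$ the claim follows from Markov's inequality. For $\eta\geq e$, the three lemmas give
    \[
        \eta\log\eta\cdot\mu(w>\eta)\leq K^2\sqrt{(1+r\kappa^4)\log(K\eta)}.
    \]
    Now $\log(K\eta)\leq(1+\log K)\log\eta\leq K\log\eta$ and $1+r\kappa^4\leq(2\kappa^2)^{2r}$. The right side is therefore at most $(2\kappa^5)^r\sqrt{\log\eta}$.
\end{proof}

\section{Variance of the score}\label{sec:variance}

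In this section we prove Lemma~\ref{lem:variance}. This is the only place where we use the representation \eqref{eq:mixture} beyond the ratio bound $w(y^{i\to b})\leq Kw(y)$.

\begin{proof}[Proof of Lemma~\ref{lem:variance}]
    The score $S_i$ is a difference of two nonnegative sums, each at most $K\delta_i$. Thus
    \begin{equation}\label{eq:diagonal}
        S_i^2\leq K^2\delta_i^2.
    \end{equation}

    Fix $i<j$. By \eqref{eq:score}, $\int S_iS_j\,d\nu=\int\cL_jS_i\,d\nu$. The coefficients $q_i(y,b)$ and the second sum in $S_i$ do not depend on $y_j$. Applying \eqref{eq:swap} in coordinate $j$ therefore gives
    \begin{equation}\label{eq:cross}
        \int S_iS_j\,d\nu=\int\sum_{b,c}q_i(y,b)q_j(y,c)\left[\frac{w(y^{i\to b})w(y^{j\to c})}{w(y)}-w(y^{i\to b,\,j\to c})\right]d\mu(y).
    \end{equation}

    We express the bracket through the conditional law of the mixture index. Given $y$, let $\E_y$ denote expectation over a random $z$ with probabilities $m(z)\prod_lh_{z,l}(y_l)/g(y)$. Define
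    \[
        R_i(b):=\frac{g(y^{i\to b})}{g(y)}=\E_y\left[\frac{h_{z,i}(b)}{h_{z,i}(y_i)}\right],\qquad\xi_i(b):=\frac{h_{z,i}(b)}{R_i(b)\,h_{z,i}(y_i)}-1.
    \]
    Then $\E_y\xi_i(b)=0$, $\kappa^{-1}\leq R_i(b)\leq\kappa$ and $|\xi_i(b)|\leq\kappa^2$. Each term of \eqref{eq:mixture} is a product over the coordinates, so for $i\neq j$,
    \[
        \frac{g(y^{i\to b,\,j\to c})}{g(y)}=R_i(b)R_j(c)\big(1+\E_y[\xi_i(b)\xi_j(c)]\big).
    \]
    In particular $\E_y[\xi_i(b)\xi_j(c)]>-1$. By Bernoulli's inequality, $(1+x)^r\geq1+rx$ for $x>-1$ and $r\geq1$. Hence the bracket in \eqref{eq:cross} satisfies
    \[
        w(y)R_i(b)^rR_j(c)^r\Big[1-\big(1+\E_y[\xi_i(b)\xi_j(c)]\big)^r\Big]\leq-r\,w(y)R_i(b)^rR_j(c)^r\,\E_y[\xi_i(b)\xi_j(c)].
    \]
    The weights $q_i(y,b)q_j(y,c)$ are nonnegative, so we may sum this inequality. With
    \[
        \Xi_i:=\sum_bq_i(y,b)R_i(b)^r\xi_i(b),
    \]
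    we obtain $\int S_iS_j\,d\nu\leq-r\int\E_y[\Xi_i\Xi_j]\,d\nu$. Both sides are symmetric in $i$ and $j$. Summing over $i\neq j$,
    \[
        \sum_{i\neq j}\int S_iS_j\,d\nu\leq r\int\Big(\sum_i\E_y\Xi_i^2-\E_y\Big(\sum_i\Xi_i\Big)^2\Big)d\nu\leq r\sum_i\int\E_y\Xi_i^2\,d\nu.
    \]
    Since $|\Xi_i|\leq K\kappa^2\delta_i$, adding \eqref{eq:diagonal} proves the lemma.
\end{proof}

\section{Stopped energy bound}\label{sec:energy}

\begin{proof}[Proof of Lemma~\ref{lem:energy}]
    Condition on $y_1,\dots,y_{i-1}$ under $\nu$, and write $\E_i$ for the conditional expectation. The coordinate $y_i$ has conditional law $\lambda_i\pi\leq K\pi$. By Jensen's inequality,
    \[
        \E_i\delta_i^2\leq K\sum_{a,b}\pi(a)\pi(b)\big(u_i(a)-u_i(b)\big)^2=2K\sum_a\pi(a)u_i(a)^2.
    \]
    For $0<x\leq K$, Taylor's formula gives $(x-1)^2\leq2K(x\log x-x+1)$. Therefore
    \[
        \E_i\delta_i^2\leq4K^2\one_{\{i\leq\sigma\}}\sum_a\pi(a)\lambda_i(a)\log\lambda_i(a)=4K^2\,\E_i\big[\one_{\{i\leq\sigma\}}\log\lambda_i(y_i)\big].
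    \]
    Summing over $i$ and taking expectations yields $\sum_i\int\delta_i^2\,d\nu\leq4K^2\int\log w_\sigma\,d\nu$. Finally, $w_{\sigma-1}\leq\eta$ and $\lambda_\sigma\leq K$, so $w_\sigma\leq K\eta$.
\end{proof}

\section{Extremal sets}\label{sec:extremal}

We now prove Lemma~\ref{lem:extremal}. The sets are level sets of products of extremizers for hypercontractivity. This is the usual way to show that hypercontractive exponents are sharp for sets (compare \cite{AG,Nair}). Here we also need to balance the measures of the two sets and to keep track of polynomial factors.

Assume that $P$ is not a product measure, and use Lemma~\ref{lem:interior} to fix $(s,t)\in\cR\cap(0,1)^2$ with $s+t=1+\theta$. A \emph{block} is a pair $(U,V)$ of real random variables satisfying
\begin{equation}\label{eq:block}
    \E e^U=\E e^V=1,\qquad\E[e^{sU+tV}\mid U]=e^U,\qquad\E[e^{sU+tV}\mid V]=e^V,
\end{equation}
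which has one of the following two forms.
\begin{itemize}
    \item \emph{Discrete:} $(U,V)=(\log f(X_1),\log g(Y_1))$ for positive nonconstant functions $f,g$.
    \item \emph{Gaussian:} $(U,V)$ is Gaussian with the covariance matrix of $(\phi(X_1),\psi(Y_1))$, for some nonzero centered functions $\phi,\psi$.
\end{itemize}
Because $P$ has full support, the law of a block is not carried by a line. Its \emph{drift} is the vector $d=(\E[Ue^U],\E[Ve^V])$. Both entries are positive, being relative entropies of nonconstant densities.

\begin{lemma}\label{lem:blocks}
    There is a block with $d_1\geq d_2$, and there is a block with $d_1\leq d_2$.
\end{lemma}
\begin{proof}
    By symmetry it suffices to find the first one. Throughout, $f$ is evaluated at $X_1$ and $g$ at $Y_1$. For small $\delta>0$, put $s':=s+\delta+\delta^2$ and $t':=t-\delta$. Then $(s',t')\notin\cR$, so
    \[
        Z:=\max\big\{\E[f^{s'}g^{t'}]:f,g\geq0,\ \E f=\E g=1\big\}>1.
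    \]
    Let $(f,g)$ be a maximizer. The equality case of H\"older's inequality gives
    \begin{equation}\label{eq:euler}
        Zf^{1-s'}=\E[g^{t'}\mid X_1],\qquad Zg^{1-t'}=\E[f^{s'}\mid Y_1].
    \end{equation}
    Each right side has maximum at most $\kappa$ times its minimum. So $f$ and $g$ are bounded above and away from zero, uniformly for small $\delta$.

    Set $D_1:=\E[f\log f]$ and $D_2:=\E[g\log g]$. By \eqref{eq:euler}, the law $Q:=Z^{-1}f^{s'}g^{t'}P$ has marginals $fP_X$ and $gP_Y$. Using $(s,t)\in\cR$ and Jensen's inequality,
    \[
        1\geq\E[f^sg^t]=Z\,\E_Q\big[f^{-\delta-\delta^2}g^{\delta}\big]\geq Z\exp\big(-(\delta+\delta^2)D_1+\delta D_2\big).
    \]
    Hence $D_2<(1+\delta)D_1$, and $Z\to1$ as $\delta\to0$. Pass to a sequence $\delta\to0$ along which $(f,g)\to(f_0,g_0)$.

    Suppose that $(f_0,g_0)\neq(1,1)$. The limit of \eqref{eq:euler} shows that neither function is constant and that $(\log f_0,\log g_0)$ satisfies \eqref{eq:block}. This is a discrete block with $d_1\geq d_2$.

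    Suppose instead that $(f_0,g_0)=(1,1)$. Let $\epsilon:=\|f-1\|_2+\|g-1\|_2$, which is positive because $Z>1$. Along a subsequence, $(f-1)/\epsilon\to\phi$ and $(g-1)/\epsilon\to\psi$, where $\phi,\psi$ are centered and not both zero. Since $Z=1+O(\epsilon^2)$, linearizing \eqref{eq:euler} gives
    \[
        (1-s)\phi=t\,\E[\psi\mid X_1],\qquad(1-t)\psi=s\,\E[\phi\mid Y_1].
    \]
    Thus both functions are nonzero. Writing $\sigma_1:=\E\phi^2$, $\sigma_2:=\E\psi^2$ and $\sigma_{12}:=\E[\phi\psi]$, we get
    \begin{equation}\label{eq:cov}
        (1-s)\sigma_1=t\sigma_{12},\qquad(1-t)\sigma_2=s\sigma_{12}.
    \end{equation}
    Also $D_l/\epsilon^2\to\sigma_l/2$ for $l=1,2$, so $\sigma_2\leq\sigma_1$. Let $(U,V)$ be Gaussian with this covariance and mean $(-\sigma_1/2,-\sigma_2/2)$. By \eqref{eq:cov}, $sU+tV$ has variance $s\sigma_1+t\sigma_2$, so $\E e^{sU+tV}=1$. Tilting by $e^{sU+tV}$ shifts the mean of $U$ by $s\sigma_1+t\sigma_{12}=\sigma_1$, exactly as tilting by $e^U$ does. The same holds for $V$. This proves \eqref{eq:block}, and the drift is $(\sigma_1/2,\sigma_2/2)$.
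\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:extremal}]
    Let $d^+,d^-$ be the drifts of the two blocks in Lemma~\ref{lem:blocks}. There are $\ell_+,\ell_-\geq0$ with $\ell_+d^++\ell_-d^-=(1,1)$. For large $L$, let $(U,V)$ be the sum of $\lfloor\ell_+L\rfloor$ copies of the first block and $\lfloor\ell_-L\rfloor$ copies of the second, all independent. Constants below depend only on $P$.

    Let $\Q$ be the probability measure with density $e^{sU+tV}$. Under $\Q$ the summands remain independent. By \eqref{eq:block}, the law of $U$ under $\Q$ is its original law tilted by $e^U$, and likewise for $V$. In particular $\E_\Q(U,V)=(L,L)+O(1)$.

    Write $(U,V)=W+W'$, where $W$ collects the copies of a block whose coefficient $\ell_\pm$ is positive. Lemma~\ref{lem:local}(i), applied to $W$, shows that $U$ lies in any unit interval with $\Q$-probability $O(L^{-1/2})$. Therefore
    \begin{equation}\label{eq:marginal}
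        \P(U\geq L)=\E_\Q\big[e^{-U}\one_{\{U\geq L\}}\big]\leq C_1e^{-L}L^{-1/2},
    \end{equation}
    and the same bound holds for $V$. By Chebyshev's inequality, $W'$ is within $O(\sqrt L)$ of its mean with $\Q$-probability at least $\frac12$. Conditioning on $W'$ and applying Lemma~\ref{lem:local}(ii) gives $\Q((U,V)\in[L,L+C_0]^2)\geq c_1/L$. Hence
    \begin{equation}\label{eq:joint}
        \P(U\geq L,\ V\geq L)=\E_\Q\big[e^{-sU-tV}\one_{\{U\geq L,\,V\geq L\}}\big]\geq c_2e^{-(1+\theta)L}L^{-1}.
    \end{equation}

    If all summands are discrete, then $A:=\{U\geq L\}$ is an event for $X$ and $B:=\{V\geq L\}$ is an event for $Y$. Otherwise, replace each Gaussian summand by its mean plus $N^{-1/2}\sum_{i}(\phi(X_i),\psi(Y_i))$, where the sum runs over $N$ new indices. As $N\to\infty$ the resulting pair converges in law to $(U,V)$, whose marginals have no atoms. In both cases we obtain sets $A,B$ satisfying \eqref{eq:marginal} and \eqref{eq:joint} up to a factor of $2$.

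    Given a small $\alpha$, choose $L$ with $2C_1e^{-L}L^{-1/2}=\alpha$. Then $L\leq\log\frac1\alpha$, and the right side of \eqref{eq:joint} is a constant multiple of $\alpha^{1+\theta}L^{-(1-\theta)/2}$. Since $\theta\leq1$, the lemma follows.
\end{proof}

\section{Additional proofs}

\begin{lemma}\label{lem:interior}
    If the source $P$ is not a product measure, then $s+t$ attains its maximum over $\cR$ at a point of $(0,1)^2$.
\end{lemma}
\begin{proof}
    By the Cauchy--Schwarz inequality, $(\frac12,\frac12)\in\cR$. This settles the case $\theta=0$. If $\theta>0$, every maximizer has $s,t>0$. Suppose that $s=1$. Letting $f$ concentrate at a point gives $\E[g^t\mid X_1]\leq(\E g)^t$ for all positive $g$. Take $g=1+\epsilon\psi$ with $\psi$ centered, and let $\epsilon\to0$ from both sides. We find $\E[\psi(Y_1)\mid X_1]=0$ for every centered $\psi$, so $P$ is a product measure, a contradiction. The case $t=1$ is symmetric.
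\end{proof}

\begin{lemma}\label{lem:local}
    Let $W_N$ be a sum of $N$ independent copies of a random vector in $\mathbb{R}^2$ that is either Gaussian or finitely valued, and whose law is not carried by a line. There is a constant $C_0$ with the following properties.
    \begin{enumerate}
        \item[(i)] Each coordinate of $W_N$ lies in any given unit interval with probability at most $C_0/\sqrt N$.
        \item[(ii)] For every $R$ there is $c>0$ such that $\P(W_N\in z+[0,C_0]^2)\geq c/N$ for all large $N$ and all $z$ with $|z-\E W_N|\leq R\sqrt N$.
    \end{enumerate}
\end{lemma}
\begin{proof}
    The Gaussian case follows from the formula for the density. In the finitely valued case, (i) follows from the Berry--Esseen theorem. For (ii), choose three values $v_1,v_2,v_3$ of the summand that are not collinear. Take $C_0$ so large that every square of side $C_0$ meets every translate of the lattice generated by $v_1-v_3$ and $v_2-v_3$.

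    Condition on the number of occurrences of each of the other values. With probability at least $\frac12$, all these numbers are within $O(\sqrt N)$ of their means. On this event, the counts $(n_1,n_2,n_3)$ of the three chosen values are trinomial with a number of trials of order $N$. Moreover, $W_N$ is a fixed vector plus $n_1(v_1-v_3)+n_2(v_2-v_3)$, and its conditional mean is within $O(\sqrt N)$ of $\E W_N$. The square $z+[0,C_0]^2$ therefore contains a point corresponding to counts within $O(\sqrt N)$ of their conditional means. By Stirling's formula, these counts have conditional probability at least a constant times $1/N$.
\end{proof}

\section{Statement on AI use}
The arguments and text of this paper were produced by an AI system. The proofs have not been checked in a proof assistant.

\end{document}
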